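\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\def\oo{\mathfrak o}
\def\pp{\mathfrak p}
\def\fg{\mathfrak g}
\def\fb{\mathfrak b}
\def\fF{\mathfrak F}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\bC{\mathbb C}
\def\bF{\mathbb F}
\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}
\def\la{\langle}
\def\ra{\rangle}
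\def\vph{\varphi}

\begin{document}

\title{The local Langlands correspondence for split classical groups\\
in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the local Langlands correspondence for the split symplectic and special orthogonal groups over a local function field of any characteristic, including two, starting from the correspondence over $p$-adic fields. Parameters and their enhancements are characterized by intertwining operators, the packets are stable, and the formal degree conjecture holds. The main new step is a bound for the level of a square-integrable representation in terms of its formal degree, uniform in the field.
\end{abstract}

\section*{Introduction}

Let $F$ be a nonarchimedean local field of residual characteristic $p$, and let $G$ be one of the split groups $Sp_{2n}$, $SO_{2n+1}$, $SO_{2n}$ over $F$. For $p$ odd, Goldberg, Kutzko and Stevens~\cite{GKS} constructed covers for the self-dual supercuspidal representations of the Siegel Levi subgroup. They expected the Hecke algebras of these covers to locate poles of $L$-functions, and so to tell symplectic Galois representations from orthogonal ones. Covers for the other Levi subgroups were found by Miyauchi and Stevens~\cite{MS}, and were used in~\cite{BHS} to compute Jordan blocks. Behind this programme lies a dictionary: the reducibility points attached to a representation of $G$ should describe a Galois representation with image in the dual group, and each such Galois representation should arise from a prescribed number of representations of $G$. In characteristic zero this is a theorem of Arthur~\cite{Ar}. Types make no distinction between the characteristics, but in positive characteristic the dictionary has been known only for large $p$. We prove it for all $p$.

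\medskip

Suppose that $F$ has characteristic $p$. Theorem~\ref{main} gives a bijection between the irreducible tempered representations of $G$ and the pairs $(\vph,\eta)$ formed by a bounded Langlands parameter and a character of its component group. (For $SO_{2n}$, as in~\cite{Ar}, both sides are taken modulo the outer automorphism.) The bijection is canonical: $\vph$ is determined by Plancherel measures, and $\eta$ by self-intertwining operators and a Whittaker datum. Every packet is stable and has exactly one generic member, formal degrees are given by the formula of Hiraga, Ichino and Ikeda~\cite{HII}, and the supercuspidal members are those predicted by M{\oe}glin's criterion. In particular we obtain the reducibility points for induction from every supercuspidal representation of a maximal Levi subgroup.

The closest earlier work is that of Ganapathy and Varma~\cite{GV}. They obtained a correspondence for the same groups, when $p$ is large compared with $n$, by applying the theory of close local fields of Deligne and Kazhdan~\cite{De,Ka} to Arthur's theorem; the case of $GSp_4$, with $p$ odd, is due to Ganapathy~\cite{Ga}. We follow their strategy. Global methods also attach parameters to representations in characteristic $p$: see Lomel\'\i~\cite{Lo} for generic representations, and Gan and Lomel\'\i~\cite{GL}, Genestier and Lafforgue~\cite{GeL}, and Gan, Harris and Sawin~\cite{GHS} in general. These constructions do not determine the fibres of the map.

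The difficulty in using close fields is to bound the depth of all members of a packet in terms of the parameter, uniformly over increasingly ramified $p$-adic fields. In~\cite{GV} this comes from the endoscopic character identities, and it is here that $p$ must be large. We use formal degrees instead. The Euler--Poincar\'e formula of Schneider and Stuhler~\cite{SS} expresses a formal degree through dimensions of representations of a pro-$p$ group. If the formal degree is small, then one of these dimensions is not divisible by a large power of $p$, and this produces a vector of small level. The argument works for every $p$ and every split semisimple group.

We take the results in characteristic zero as input; they are collected in Theorem~\ref{zero}. As explained in~\cite{AGIKMS}, Arthur's classification rests on the twisted weighted fundamental lemma, and our theorem shares this dependence. For $Sp_{2n}$ and $SO_{2n}$ we also use the preprint~\cite{BP}.

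\medskip

The paper is arranged as follows. In~\S\S\ref{S1.1}--\ref{S1.3} we fix notation and formulate the correspondence, and in~\S\ref{S1.4} we recall close local fields. In~\S\ref{S2.1} we transfer induced representations and intertwining operators, and use them to attach a parameter to each tempered representation. The bound on levels is proved in~\S\ref{S2.2}, and characters are treated in~\S\ref{S2.3}. These results are combined in~\S\ref{S2.4}, which ends with the consequences for reducibility and Hecke algebras.

\section{Preliminaries}\label{S1}

All local fields are nonarchimedean, with ring of integers $\oo$, maximal ideal $\pp$ and residue field $\bF_q$. Representations are smooth and complex, and parabolic induction $I_P$ is normalized. Haar measures give volume $1$ to groups of integral points, and $\deg(\pi)$ denotes the formal degree.

For a split reductive group scheme $H$ over $\bZ$, we put $K=H(\oo)$ and write $K_m$, $m\ge1$, for the kernel of $K\to H(\oo/\pp^m)$. Let $\cH_m$ be the Hecke algebra of $K_m$, with identity $1_m$. A representation has \emph{level $m$} if it is generated by its $K_m$-fixed vectors; it then has level $m+1$ also. The representations of level $m$ form a direct factor of the category of smooth representations, equivalent to the category of $\cH_m$-modules, and parabolic induction preserves level $m$ (see~\cite[\S3]{Be}).

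We fix a pinning of $H$ over $\bZ$, with Borel subgroup $B=TN$ and root subgroups $u_\alpha$. With a nontrivial additive character $\psi$ it defines a nondegenerate character $\psi_N$ of $N$, and \emph{generic} refers to this character.

\subsection{Classical groups and parameters}\label{S1.1}

Let $F$ be any local field, and let $G=G_n$ be $Sp_{2n}$, $SO_{2n+1}$ or $SO_{2n}$, where $n\ne1$ in the last case. These are the Chevalley group schemes, so in characteristic two the orthogonal groups are those of quadratic forms. The dual group is $SO_{2n+1}(\bC)$, $Sp_{2n}(\bC)$ or $SO_{2n}(\bC)$, and we put $R=\Lambda^2$, $\Sym^2$ or $\Lambda^2$ respectively. Let $\Pi(G,F)$ be the set of classes of irreducible tempered representations of $G(F)$. For $SO_{2n}$ we identify $\pi$ with its conjugate $\pi^\epsilon$ by the pinned outer automorphism; in the other cases we put $\epsilon=1$.

Let $\Phi(G,F)$ be the set of isomorphism classes of representations $\vph$ of $W_F\times SL_2(\bC)$, bounded on $W_F$, which factor through the standard representation of the dual group. We write $S_a$ for the irreducible representation of $SL_2(\bC)$ of dimension $a$. Let $\vph_i$, $i\in I$, be the distinct irreducible constituents of $\vph$ which are self-dual of the same type (orthogonal or symplectic) as the dual group. For $J\subset I$, put $\vph_J=\bigoplus_{i\in J}\vph_i$. The component group of the centralizer of $\vph$ is
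$$
A_\vph=\{J\subset I:\dim\vph_J\hbox{ is even}\},
$$
under symmetric difference. Let $\cS_\vph$ be its quotient by the image of the centre of the dual group. We call $\vph$ \emph{discrete} if $\vph=\vph_I$. For an irreducible representation $\tau$ of $GL_r(F)$, we write $\vph_\tau$ for its Langlands parameter.

For a representation $V$ of $W_F\times SL_2(\bC)$, with Artin conductor $a(V)$, put
$$
\Gamma(s,V)=q^{a(V)}\,\frac{L(1+s,V)\,L(1-s,V^\vee)}{L(s,V)\,L(-s,V^\vee)}.
$$
This is $\gamma(s,V,\psi_0)\gamma(-s,V^\vee,\psi_0^{-1})$, for $\psi_0$ of conductor $\oo$.

\begin{Lemma}\label{gamma} Suppose that $V$ is bounded on $W_F$.
\begin{enumerate}
\item $\Gamma(s,V)$ tends to $q^{\Sw(V)+\dim V}$ as $s\to+\infty$, where $\Sw$ is the Swan conductor.
\item Let $\rho$ be a bounded irreducible representation of $W_F$, and let $m_a$ be the multiplicity of $\rho\otimes S_a$ in $V$. For $a\ge1$, the order of the pole of $\Gamma(s,\rho^\vee\otimes V)$ at $s=\frac{a+1}2$ is $m_a-m_{a+2}$. In particular this function determines all the $m_a$.
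\end{enumerate}
\end{Lemma}

\begin{proof} If $L(s,V)^{-1}$ has degree $d$ in $q^{-s}$, then the quotient of $L$-factors tends to $q^d$, while $a(V)=\Sw(V)+\dim V-d$. This gives (i). For (ii), the only real poles of $L(s,\rho^\vee\otimes V)$, or of the $L$-factor of the dual, are at the points $s=-\frac{a-1}2$, with order $m_a$.
\end{proof}

\subsection{Intertwining operators}\label{S1.2}

Let $P=LU$ be the standard parabolic subgroup of $G_{n+r}$ with $L=GL_r\times G_n$, and let $P_-=LU_-$ be its opposite. Let $\tau$, $\pi$ be irreducible tempered representations of $GL_r(F)$, $G_n(F)$, and put $\tau_s=\tau|\det|^s$. The operator
$$
J_{P_-|P}(s):I_P(\tau_s\otimes\pi)\to I_{P_-}(\tau_s\otimes\pi),\qquad
(J_{P_-|P}(s)f)(g)=\int_{U_-}f(ug)\,du,
$$
converges for large real part of $s$ and is rational in $q^{-s}$, when induced representations are realized on functions on $K$ (see~\cite[\S IV]{Wa}). The Plancherel measure is the rational function given by
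$$
J_{P|P_-}(s)\,J_{P_-|P}(s)=\mu(s,\tau\otimes\pi)^{-1}.
$$
Now suppose that $r$ is even and $\tau$ is self-dual. Let $w\in G_{n+r}(\bZ)$ be the Tits representative of the nontrivial element of the relative Weyl group of $L$. It centralizes $G_n$, and acts on $GL_r$ by an automorphism taking $\tau$ to its contragredient. We fix $A\ne0$ with $A\,\tau(w^{-1}xw)=\tau(x)A$, for $x\in GL_r(F)$, and define an operator from $I_P(\tau_s\otimes\pi)$ to $I_P(\tau_{-s}\otimes\pi)$ by
$$
(M(s,\tau\otimes\pi)f)(g)=(A\otimes1)\,(J_{P_-|P}(s)f)(w^{-1}g).
$$

\subsection{The correspondence}\label{S1.3}

By a \emph{Langlands correspondence} for $G$ over $F$ we mean a bijection $\pi\mapsto(\vph_\pi,\eta_\pi)$ from $\Pi(G,F)$ to the set of pairs $(\vph,\eta)$, with $\vph\in\Phi(G,F)$ and $\eta$ a character of $\cS_\vph$, having the next three properties. We write $\Pi_\vph=\{\pi:\vph_\pi=\vph\}$.
\begin{enumerate}
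\item[(L1)] For every irreducible tempered representation $\tau$ of every $GL_r(F)$,
$$
\mu(s,\tau\otimes\pi)=\Gamma(s,\vph_\tau\otimes\vph_\pi)\,\Gamma(2s,R\vph_\tau).
$$
\item[(L2)] $\pi$ is generic if and only if $\eta_\pi=1$.
\item[(L3)] Let $J\in A_\vph$ be nonempty and let $\tau$ have parameter $\vph_J$. There are $d\in\bZ$ and $c\in\bC^\times$ such that, for every $\pi\in\Pi_\vph$, the operator $s^dM(s,\tau\otimes\pi)$ is holomorphic at $s=0$ and its value there is the scalar $c\,\eta_\pi(J)$.
\end{enumerate}
There is at most one such bijection. Indeed, (L1) determines $\vph_\pi$, by Lemma~\ref{gamma}(ii), and then (L3) determines $\eta_\pi$, by comparison with the generic member of the packet. We consider four further properties.
\begin{enumerate}
\item[(L4)] $\pi$ is square-integrable if and only if $\vph=\vph_\pi$ is discrete, and then
$$
\deg(\pi)=\frac{|G(\bF_q)|}{q^{\dim G}}\cdot\frac{|\gamma(0,R\vph,\psi_0)|}{|A_\vph|}.
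$$
\item[(L5)] If $\vph=\vph_0\oplus\bigoplus_{i=1}^j(\vph_{\tau_i}\oplus\vph_{\tau_i}^\vee)$, with $\vph_0$ discrete and the $\tau_i$ square-integrable, then $\Pi_\vph$ consists of the irreducible constituents of the representations induced from $\tau_1\otimes\cdots\otimes\tau_j\otimes\pi_0$, for $\pi_0\in\Pi_{\vph_0}$.
\item[(L6)] $\pi$ is supercuspidal if and only if $\vph_\pi$ is discrete and, for each constituent $\rho\otimes S_a$ with $a\ge2$, the following holds. If $a=2$ then $\eta_\pi(\{\rho\otimes S_2\})=-1$; if $a>2$ then $\rho\otimes S_{a-2}$ is a constituent and $\eta_\pi(\{\rho\otimes S_a,\rho\otimes S_{a-2}\})=-1$.
\item[(L7)] The sum of characters $\Theta_\vph=\frac12\sum_{\pi\in\Pi_\vph}(\Theta_\pi+\Theta_{\pi^\epsilon})$ is constant on strongly regular semisimple stable conjugacy classes.
\end{enumerate}

\begin{Theorem}[Arthur and others]\label{zero}
If $F$ has characteristic zero, then $G$ has a Langlands correspondence over $F$, and it satisfies {\rm(L4)--(L7)}.
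\end{Theorem}

The bijection, the first assertion of (L4), (L5) and (L7) are in~\cite[Theorems~1.5.1, 2.2.1 and \S2.4]{Ar}. Property (L1) is equivalent to the multiplicativity of the normalized intertwining operators~\cite[Proposition~2.3.1]{Ar}. For (L2), see~\cite[Proposition~8.3.2]{Ar}, \cite{Va} and~\cite{At}. Property (L3) is a case of the local intertwining relation~\cite[Theorems~2.4.1, 2.4.4]{Ar} (see also~\cite{At,AGIKMS}): $M(s,\tau\otimes\pi)$ is the normalized operator multiplied by a scalar function depending only on $\tau$, $A$ and $\vph$, and the normalized operator is $\eta_\pi(J)$ at $s=0$. The formula in (L4) is the conjecture of~\cite{HII}, proved in~\cite{ILM} for $SO_{2n+1}$ and in~\cite{BP} for the other groups. Property (L6) is due to M{\oe}glin~\cite{Mo}; see also~\cite{Xu}.

\subsection{Close local fields}\label{S1.4}

From now on $F=\bF_q((t))$. For $e\ge1$, let $F_e$ be obtained from the unramified extension of $\bQ_p$ with residue field $\bF_q$ by adjoining a root $\varpi_e$ of $X^e-p$. Then $\oo/\pp^e\simeq\oo_e/\pp_e^e$, with $t\mapsto\varpi_e$.

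We say that a sequence $x_e\in F_e$ \emph{converges} to $x=\sum a_it^i\in F$ if, for each $l$, we have $x_e-\sum_{i<l}[a_i]\varpi_e^i\in\pp_e^l$ for all large $e$; here $[a]$ is the Teichm\"uller lift. Since the valuation of $p$ tends to infinity, limits respect the field operations. (Compare the families of fields in~\cite{LH}.) Convergence in a linear group scheme over $\bZ$ is defined by coordinates. Each element of $H(F)$, of $K$, or of the unipotent radical of a parabolic subgroup containing $T$, is a limit of elements of the corresponding groups over $F_e$, since these groups are generated by root elements and torus elements. If $g_e$ and $g'_e$ have the same limit in $H(F)$, then $g_e\in g'_eK_m$ for large $e$. We choose additive characters $\psi_e$ of $F_e$, with the same conductor $\pp^{c_0}$ as $\psi$, which agree with $\psi$ on $\pp^{c_0-e}/\pp^{c_0}$.

\begin{Theorem}[{Kazhdan~\cite{Ka}}]\label{kaz}
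Fix $H$ and $m$. For large $e$ there is a volume-preserving bijection
$$
K_m\,k\,\lambda(t)\,k'K_m\ \longmapsto\ K_m\,k_e\,\lambda(\varpi_e)\,k'_eK_m
$$
between the $K_m$-double cosets of $H(F)$ and of $H(F_e)$, and it induces an isomorphism of the algebras $\cH_m$. Here $\lambda$ is a cocharacter of $T$, and $k_e,k'_e\in H(\oo_e)$ are congruent to $k,k'\in H(\oo)$ modulo $\pp^m$.
\end{Theorem}

We get an equivalence $\pi\mapsto\pi_e$ between the categories of representations of level $m$. For large $e$ it is compatible with increasing $m$, and with automorphisms of $H$ over $\bZ$ preserving $T$. Matrix coefficients of $K_m$-fixed vectors take equal values on corresponding double cosets. So the equivalence preserves supercuspidality, temperedness, square-integrability and formal degrees (cf.~\cite{Ba}). If $g_e\to g$, then the double cosets of $g$ and $g_e$ correspond for large $e$.

On the Galois side, Deligne~\cite{De} identifies the quotients of $W_F$ and $W_{F_e}$ by their $e$-th ramification subgroups in the upper numbering. This gives a bijection $V\mapsto V_e$ between representations of depth less than $e$, which preserves tensor operations, depth, conductors and $L$-factors. In particular it preserves $\Gamma(s,V)$, $|\gamma(0,V,\psi_0)|$ and the groups $A_\vph$, $\cS_\vph$. For an irreducible representation $\tau$ of $GL_r(F)$ we have, by~\cite{Ga} or~\cite{ABPS},
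\begin{equation}\label{GLn}
\vph_{\tau_e}=(\vph_\tau)_e\qquad\hbox{for large }e.
\end{equation}

\section{Formal Degrees and the Correspondence}\label{S2}

\subsection{Induced representations}\label{S2.1}

The first two lemmas are variants of results of Lemaire~\cite{Le} and Ganapathy~\cite{Ga}. We give proofs in the form we need.

Let $P=LU$ be a parabolic subgroup of $H$ with $L\supset T$, and let $\sigma$ be a representation of $L(F)$ of level $m$. Restriction to $K$ identifies $I_P(\sigma)^{K_m}$ with the space $\cV_P$ of functions $f:H(\oo/\pp^m)\to\sigma^{K_m\cap L}$ such that $f(xk)=\sigma(x)f(k)$ for $x\in P(\oo/\pp^m)$. For large $e$, the same space is $I_P(\sigma_e)^{K_m}$.

\begin{Lemma}\label{ind} Fix $m$. The following hold for all large $e$.
\begin{enumerate}
\item For every $\sigma$ of level $m$, the two actions of $\cH_m$ on $\cV_P$ agree. In particular $I_P(\sigma)_e\simeq I_P(\sigma_e)$.
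\item An irreducible representation $\pi$ of $H(F)$ of level $m$ is generic if and only if $\pi_e$ is generic.
\end{enumerate}
\end{Lemma}

\begin{proof} The algebra $\cH_m$ is generated by $K/K_m$ and the elements $h_\lambda=1_m\lambda(t)1_m$, for $\lambda$ in a finite set of generators of the monoid of dominant cocharacters. In (i), the actions of $K/K_m$ agree. Choose $l$ with $\lambda(t)^{-1}K_l\lambda(t)\subset K_m$ for these $\lambda$. Then $(h_\lambda f)(k)$ is the average of $f(ky\lambda(t))$ over $y\in K_m/K_l$. For each of the finitely many triples $(\lambda,k,y)$, with $k$ taken modulo $K_m$, write
$$
k\,y\,\lambda(t)=u\,x\,k',\qquad u\in U(F),\ x\in L(F),\ k'\in K.
$$
Since $(h_\lambda f)(k)$ is fixed by $K_m\cap L$, it is the average of the vectors $\delta_P^{1/2}(x)\,\sigma(1_mx1_m)f(k')$, where now $1_m$ refers to $L$. Choose sequences converging to $k,y,u,x,k'$. For large $e$ we have $k_ey_e\lambda(\varpi_e)\in u_ex_ek'_eK_m$, the double cosets of $x$ and $x_e$ correspond, and $\delta_P(x)=\delta_P(x_e)$. The same formula therefore computes $h_\lambda f$ over $F_e$.

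For (ii), let $\cW$ be the space of $K_m$-fixed vectors in $\Ind_{N(F)}^{H(F)}\psi_N$. Then $\pi$ is generic if and only if $\Hom_{\cH_m}(\pi^{K_m},\cW)\ne0$. Put $W(\nu,k)=W(\nu(t)k)$, for $W\in\cW$ and $\nu$ a cocharacter. This identifies $\cW$ with the space of functions of $\nu$ and $k\in K/K_m$ such that
$$
W(\nu,uk)=\prod_{\alpha\ \rm simple}\psi(t^{\la\alpha,\nu\ra}u_{(\alpha)})\;W(\nu,k),\qquad u\in N(\oo),
$$
where the $u_{(\alpha)}$ are the simple root coordinates of $u$. Such a function vanishes unless $\la\alpha,\nu\ra\ge c_0-m$ for all simple $\alpha$. So the space is the same over $F_e$, for $e\ge m$. Writing $ky\lambda(t)=u\,\nu'(t)k'$, with $u\in N(F)$, we find that $(h_\lambda W)(\nu,k)$ is the average of
$$
\prod_{\alpha\ \rm simple}\psi(t^{\la\alpha,\nu\ra}u_{(\alpha)})\;W(\nu+\nu',k').
$$
Only finitely many $u$ occur. The exponents $\la\alpha,\nu\ra$ are bounded below, and a factor is $1$ when its exponent is large. So only finitely many values of $\psi$ are involved, and we conclude as in (i).
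\end{proof}

We return to the notation of~\S\ref{S1.2}.

\begin{Lemma}\label{ops} Let $\tau$ and $\pi$ have level $m$. For large $e$, the restrictions of $J_{P_-|P}(s)$ to $\cV_P$, formed over $F$ and over $F_e$, are equal. Hence
$$
\mu(s,\tau\otimes\pi)=\mu(s,\tau_e\otimes\pi_e).
$$
If $r$ is even and $\tau$ is self-dual, then $M(s,\tau\otimes\pi)$ and $M(s,\tau_e\otimes\pi_e)$ agree on $\cV_P$, for a choice of $A_e$ independent of $\pi$.
\end{Lemma}

\begin{proof} By Lemma~\ref{ind}, both operators are $\cH_m$-linear maps $\cV_P\to\cV_{P_-}$ for the same module structures, whatever the value of $s$. For $s$ outside a countable set, the space of such maps has dimension one, by the geometric lemma and a comparison of central exponents~\cite[\S IV.1]{Wa}. If $f\in\cV_P$ is supported on $PK_m$, then over either field
$$
(J_{P_-|P}(s)f)(1)=\vol(U_-\cap K_m)f(1)=q^{-m\dim U}f(1).
$$
So the operators are equal. The same applies to $J_{P|P_-}(s)$. Finally $w\in G_{n+r}(\bZ)$, and conjugation by $w$ commutes with the isomorphism of Theorem~\ref{kaz} for $GL_r$. So we may take $A_e$ to agree with $A$ on $\tau^{K_m}$.
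\end{proof}

\begin{Proposition}\label{param} For each $\pi\in\Pi(G,F)$ there is a unique $\vph_\pi\in\Phi(G,F)$ satisfying {\rm(L1)}. Moreover $\vph_{\pi_e}=(\vph_\pi)_e$ for large $e$.
\end{Proposition}

\begin{proof} Apply Lemma~\ref{ops} with $\tau$ the trivial character of $GL_1$. By (L1) over $F_e$ and Lemma~\ref{gamma}(i), the Swan conductor of $\vph_{\pi_e}$ takes a constant value $b$ for large $e$. In particular $\vph_{\pi_e}$ has depth at most $b$. So $\vph_{\pi_e}=(\vph^{(e)})_e$, for a unique $\vph^{(e)}\in\Phi(G,F)$ of depth at most $b$. For each tempered $\tau$, Lemma~\ref{ops} and~\eqref{GLn} give, for large $e$,
\begin{equation}\label{mue}
\mu(s,\tau\otimes\pi)=\Gamma(s,\vph_\tau\otimes\vph^{(e)})\,\Gamma(2s,R\vph_\tau).
\end{equation}
Translating $s$ gives the same identity for the unitary unramified twists of $\tau$. Up to such twists, $W_F$ has only finitely many bounded irreducible representations of depth at most $b$ and dimension at most $2n+1$. So, for large $e$, the identity~\eqref{mue} holds simultaneously for all the corresponding $\tau$. By Lemma~\ref{gamma}(ii), $\vph^{(e)}$ is then independent of $e$. Call it $\vph_\pi$. Now~\eqref{mue} is (L1), and uniqueness again follows from Lemma~\ref{gamma}(ii).
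\end{proof}

\subsection{Formal degrees and levels}\label{S2.2}

We must show that the packets over $F_e$ with a fixed parameter do not escape to infinite level. Let $H$ be a split semisimple group scheme and $E$ a local field. Write $K^\flat_m$ for the image in $H(E)$ of the $m$-th congruence subgroup of the simply connected cover. It is a pro-$p$ subgroup of $K_m$, normalized by $K$.

\begin{Lemma}\label{comm} The commutator subgroup of $K^\flat_m$ contains $K^\flat_{10m}$.
\end{Lemma}

\begin{proof} We may assume that $H$ is simply connected. Choose $x\in E$ of valuation $m$ or $m+1$, with $\val(x)\ne\val(2)$. Then $(1+x)^2-1=x(2+x)$ has valuation at most $2m+2$. For a root $\alpha$ and $y\in\pp^m$, the commutator of $\alpha^\vee(1+x)$ and $u_\alpha(y)$ is $u_\alpha(x(2+x)y)$. So the commutator subgroup contains $u_\alpha(\pp^{3m+2})\supset u_\alpha(\pp^{5m})$, for every $\alpha$. The identity
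$$
u_\alpha(y)\,u_{-\alpha}(z)=u_{-\alpha}\Big(\frac z{1+yz}\Big)\,\alpha^\vee(1+yz)\,u_\alpha\Big(\frac y{1+yz}\Big)
$$
shows that it also contains $\alpha^\vee(1+\pp^{10m})$. The coroots generate the cocharacter lattice, so the Iwahori decomposition of $K_{10m}$ gives the result.
\end{proof}

\begin{Proposition}\label{degree} Given $H$, $q$ and $D>0$, there is an integer $m$ with the following property. Let $E$ be any local field of characteristic zero with residue field $\bF_q$, and $\pi$ an irreducible square-integrable representation of $H(E)$ with $\deg(\pi)\le D$. Then $\pi$ has a nonzero vector fixed by $K^\flat_m$.
\end{Proposition}

\begin{proof} By~\cite[\S III.4]{SS}, the Euler--Poincar\'e function of $\pi$ is a pseudo-coefficient, and its value at $1$ is the formal degree. That is,
\begin{equation}\label{EP}
\deg(\pi)=\sum_{\fF}(-1)^{\dim\fF}\,\frac{\dim\pi^{U_\fF}}{\vol(H_\fF)},
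\end{equation}
where $\fF$ runs over representatives for the orbits of facets in the building, $H_\fF$ is the stabilizer of $\fF$, and $U_\fF$ is a suitable open normal subgroup of $H_\fF$.

We take each $\fF$ in the closure of the standard chamber. Then $H_\fF$ contains the standard Iwahori subgroup, and hence $K_1$, so $\pi^{U_\fF}$ is a representation of $K^\flat_1$. By the affine Bruhat decomposition, $\vol(H_\fF)$ is a rational number depending only on $\fF$, the root datum and $q$. Choose an integer $b>0$, depending only on $H$ and $q$, such that every $b/\vol(H_\fF)$ is an integer. Choose $j$ with $p^j>bD$.

If every irreducible constituent of $\pi|_{K^\flat_1}$ had dimension divisible by $p^j$, then~\eqref{EP} would make $b\deg(\pi)$ a multiple of $p^j$. This is impossible, as $0<b\deg(\pi)<p^j$. Since $K^\flat_1$ is pro-$p$, some constituent therefore has dimension $p^i$, with $i<j$, and it is induced from a character of an open subgroup $Q$ of index $p^i$. There is a chain from $K_1^\flat$ to $Q$ of $i$ steps, each normal of index $p$. So $Q$ contains the $i$-th derived subgroup of $K^\flat_1$, and the character is trivial on the next one. Thus $\pi$ has a nonzero vector fixed by the $j$-th derived subgroup. By Lemma~\ref{comm} we may take $m=10^j$.
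\end{proof}

For symplectic groups $K_m^\flat=K_m$. For orthogonal groups we must allow for twisting, since for $p=2$ the quadratic characters of $F_e^\times$ have unbounded conductor. Let $\sn:G(E)\to E^\times/E^{\times2}$ be the spinor norm.

\begin{Lemma}\label{spin} Let $G$ be orthogonal, with $n>0$, let $E$ have characteristic zero, and let $\pi\in\Pi(G,E)$.
\begin{enumerate}
\item If $\pi$ has a nonzero $K^\flat_m$-fixed vector, then $\pi\otimes(\chi\circ\sn)$ has level $2m$, for some character $\chi$ of $E^\times/E^{\times2}$.
\item For any such character $\chi$, the parameter of $\pi\otimes(\chi\circ\sn)$ is $\vph_\pi\otimes\chi$.
\item If $\chi$ is trivial on $1+\pp^l$, then $\chi\circ\sn$ is trivial on $K_l$.
\end{enumerate}
\end{Lemma}

\begin{proof} Let $\lambda$ be the first coordinate cocharacter of $T$. It generates the cocharacter lattice modulo the coroot lattice, $2\lambda$ lies in the coroot lattice, and $\sn\lambda(x)=x$. By the Iwahori decomposition $K_l=K^\flat_l\,\lambda(1+\pp^l)$, which gives (iii).

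If $x=z^2\in1+\pp^{2m}$, then $(z-1)(z+1)\in\pp^{2m}$, so one of $\pm z$ lies in $1+\pp^m$. Hence $\lambda(x)=(2\lambda)(\pm z)\in K^\flat_m$. Thus $K_{2m}\cap\ker\sn\subset K^\flat_m$, and $K_{2m}$ acts on $\pi^{K^\flat_m}$ through a subgroup of the finite abelian group $E^\times/E^{\times2}$. Choosing an eigenvector and extending its eigencharacter gives (i).

The spinor norm of $G_{n+r}$ is trivial on $U$ and $U_-$, and restricts to $\det\cdot\sn$ on $L$. So $\mu(s,\tau\otimes\pi)$ is unchanged if we twist $\tau$ by $\chi\circ\det$ and $\pi$ by $\chi\circ\sn$. Since $R(\vph_\tau\otimes\chi)=R\vph_\tau$, assertion (ii) follows from (L1) and Lemma~\ref{gamma}(ii).
\end{proof}

\begin{Proposition}\label{finite} Let $\vph\in\Phi(G,F)$. There is a finite subset $\Sigma$ of $\Pi(G,F)$ such that $\Pi_{\vph_e}\subset\{\pi_e:\pi\in\Sigma\}$ for all large $e$.
\end{Proposition}

\begin{proof} We may assume $n>0$. For each $l$, the set $\Sigma_l$ of square-integrable members of $\Pi(G,F)$ of level $l$ is finite~\cite[\S VIII.1]{Wa}. For large $e$, it corresponds bijectively to the same set over $F_e$.

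Suppose first that $\vph$ is discrete. It is enough to show that, for large $e$, the members of $\Pi_{\vph_e}$ have a level independent of $e$. By (L4) over $F_e$, their formal degrees are independent of $e$. So Proposition~\ref{degree} gives an integer $m$ such that, for all large $e$, each $\pi'\in\Pi_{\vph_e}$ has a nonzero $K^\flat_m$-fixed vector. This finishes the symplectic case.

In the orthogonal case, Lemma~\ref{spin} gives a character $\chi$ such that $\pi'\otimes(\chi\circ\sn)=\pi_e$, for some $\pi\in\Sigma_{2m}$. Apply Proposition~\ref{param} to the members of this finite set. For large $e$ we get
$$
\vph_e\otimes\chi=(\vph_\pi)_e.
$$
Choose $l\ge2m$ greater than the depths of $\vph$ and of all the $\vph_\pi$, $\pi\in\Sigma_{2m}$. Then $\chi$ has depth less than $l$, so it is trivial on $1+\pp_e^l$. By Lemma~\ref{spin}(iii), $\pi'$ has level $l$.

In general, write $\vph$ as in (L5), with $\vph_0$ a discrete parameter for some $G_{n_0}$. (The split group $SO_2$ has no discrete parameter, so it does not occur.) Let $\Sigma_0$ be the finite set just found for $\vph_0$. Let $\Sigma$ be the set of constituents of the representations induced from $\tau_1\otimes\cdots\otimes\tau_j\otimes\pi_0$, for $\pi_0\in\Sigma_0$. It has the required property by (L5) over $F_e$, Lemma~\ref{ind}(i) and~\eqref{GLn}.
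\end{proof}

\subsection{Characters}\label{S2.3}

Two lemmas will let us transfer stability. We use the coordinates on the big cell given by the pinning, with the torus coordinates centred at $1$. They identify $K_1$ with $\pp^{\dim G}$, Haar measure with a multiple of Lebesgue measure, and the cosets of $K_a$ with the cosets of $(\pp^a)^{\dim G}$.

\begin{Lemma}\label{char} Let $\pi$ be an irreducible representation of $G(F)$, let $\gamma\in G(F)$ be strongly regular semisimple, and let $\gamma_e\to\gamma$. Then $\Theta_{\pi_e}(\gamma_e)=\Theta_\pi(\gamma)$ for large $e$.
\end{Lemma}

\begin{proof} We make Harish-Chandra's argument~\cite{HC} uniform in $e$. He shows that $T_\gamma=\int_K\pi(k\gamma k^{-1})\,dk$ has finite rank and trace $\Theta_\pi(\gamma)$. The key point is that, for $y$ conjugate to $\gamma$, the map
$$
\fg\oplus\fb\to\fg,\qquad(X,Y)\mapsto(\Ad y^{-1}-1)X+Y,
$$
is onto, where $\fg,\fb$ are the Lie algebras of $G,B$. (For a proof in any characteristic, see Prasad's appendix to~\cite{AD}.) This map is the differential at the identity of $\Psi_y(x,b)=y^{-1}xyx^{-1}b$.

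There is a constant $c$ such that, for every $K$-conjugate $y$ of $\gamma$:
\begin{itemize}
\item the image of $\fg(\oo)\oplus\fb(\oo)$ under the differential contains $\pp^c\fg(\oo)$;
\item in coordinates, $\Psi_y$ is given by power series whose coefficients of degree $i$ have valuation at least $-ci$;
\item $yK_{a+c}y^{-1}\supset K_a\cap K_{a+2c}$ for all $a\ge1$.
\end{itemize}
Indeed, $K$ is compact, the first condition depends only on $y$ modulo a fixed congruence subgroup, and the others need only a bound for the entries of $y^{\pm1}$. For the same reasons, one $c$ serves for $\gamma$ and for $\gamma_e$, for all large $e$.

Let $\pi$ have level $m$, and fix $a>\max(3c,m)$. On $K_a\times(B\cap K_a)$ the nonlinear terms of $\Psi_y$ have valuation at least $2(a-c)>a+c$. By Hensel's lemma, $\Psi_y$ takes Haar measure to the uniform measure on a lattice containing $(\pp^{a+c})^{\dim G}$. This measure is invariant under $K_{a+c}$. Put $l=a+2c$. Averaging over $y$, we see that $T_\gamma v$ is fixed by $K_l$ whenever $v$ is fixed by $B\cap K_m$.

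By the Cartan decomposition, $\pi$ is spanned by vectors $\pi(k\lambda(t))v$, with $k\in K$, $v\in\pi^{K_m}$ and $\lambda$ antidominant. The vector $\pi(\lambda(t))v$ is fixed by $B\cap K_m$, and $T_\gamma$ commutes with $K$. So the image of $T_\gamma$ lies in $\pi^{K_l}$, and
$$
\Theta_\pi(\gamma)=\tr\pi(1_l\gamma1_l).
$$
The same holds for $\pi_e$ and $\gamma_e$, with the same $l$. Theorem~\ref{kaz} at level $l$ completes the proof.
\end{proof}

The eigenvalues of an element of $G$ in the standard representation are $z_1^{\pm1},\dots,z_n^{\pm1}$, together with $1$ in the odd orthogonal case. Call the element \emph{very regular} if the $2n$ values $z_i^{\pm1}$ are distinct.

\begin{Lemma}\label{stable} Let $\gamma,\gamma'\in G(F)$ be very regular and stably conjugate. There are sequences $\gamma_e\to\gamma$ and $\gamma'_e\to\gamma'$ such that, for large $e$, the elements $\gamma_e,\gamma_e'$ are stably conjugate up to $\epsilon$.
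\end{Lemma}

\begin{proof} The coefficients of $\prod_i(X-z_i-z_i^{-1})$ define a morphism $\kappa:G\to\mathbb A^n$ over $\bZ$. Very regularity is an open condition on the value of $\kappa$, and two very regular elements are stably conjugate up to $\epsilon$ exactly when $\kappa$ takes the same value on them. Also $\kappa$ is submersive at a very regular element, since its restriction to the centralizing torus is \'etale there; this holds in every characteristic, as $z_i^2\ne1$.

Choose any sequences $\gamma_e\to\gamma$ and $\gamma''_e\to\gamma'$. Then $\kappa(\gamma''_e)-\kappa(\gamma_e)\to0$. As in the previous proof, the power series giving $x\mapsto\kappa(\gamma''_ex)$, and the index of the image of its differential, are bounded independently of $e$. Hensel's lemma gives $x_e\to1$ with $\kappa(\gamma''_ex_e)=\kappa(\gamma_e)$ for large $e$. Put $\gamma'_e=\gamma''_ex_e$.
\end{proof}

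\subsection{The correspondence in positive characteristic}\label{S2.4}

For $\vph\in\Phi(G,F)$, let $\Pi_\vph$ be the set of $\pi\in\Pi(G,F)$ whose parameter, in the sense of Proposition~\ref{param}, is $\vph$.

\begin{Lemma}\label{packet} The set $\Pi_\vph$ is finite and, for large $e$, the map $\pi\mapsto\pi_e$ is a bijection from $\Pi_\vph$ to $\Pi_{\vph_e}$.
\end{Lemma}

\begin{proof} By Proposition~\ref{param}, any finite subset of $\Pi_\vph$ injects into $\Pi_{\vph_e}$ for large $e$. So $|\Pi_\vph|\le|\cS_\vph|$, and $\Pi_\vph$ itself injects for large $e$. Let $\Sigma$ be as in Proposition~\ref{finite}. Take $e$ greater than the depths of $\vph$ and of the $\vph_\pi$, $\pi\in\Sigma$, and so large that $\vph_{\pi_e}=(\vph_\pi)_e$ for all $\pi\in\Sigma$. Each member of $\Pi_{\vph_e}$ is $\pi_e$ for some $\pi\in\Sigma$. Then $(\vph_\pi)_e=\vph_e$, so $\pi\in\Pi_\vph$.
\end{proof}

We can now prove the main result.

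\begin{Theorem}\label{main} Let $F$ be a local field of any positive characteristic, and let $G$ be one of the split groups $Sp_{2n}$, $SO_{2n+1}$ or $SO_{2n}$, with $n\ne1$ in the last case. There is a unique bijection
$$
\Pi(G,F)\longrightarrow\{(\vph,\eta):\vph\in\Phi(G,F),\ \eta\in\widehat{\cS_\vph}\},\qquad\pi\mapsto(\vph_\pi,\eta_\pi),
$$
satisfying {\rm(L1)--(L3)}. It also satisfies {\rm(L4)--(L7)}. For each $\pi$ and all large $e$, the representation $\pi_e$ has enhanced parameter $((\vph_\pi)_e,\eta_\pi)$.
\end{Theorem}

\begin{proof} Uniqueness was explained in~\S\ref{S1.3}, and Proposition~\ref{param} gives $\vph_\pi$ and (L1). Fix $\vph$. By Lemmas~\ref{packet} and~\ref{ind}(ii), and (L2) over $F_e$, the set $\Pi_\vph$ has exactly one generic member $\pi^0$, and $\eta_{\pi^0_e}=1$ for large $e$.

Let $J\in A_\vph$ be nonempty and let $\tau$ have parameter $\vph_J$. Take any $m$ such that $\tau$ and the members of $\Pi_\vph$ have level $m$. By Lemma~\ref{ops}, \eqref{GLn} and (L3) over $F_e$, for large $e$ there are $d_e$ and $c_e\ne0$ such that, for all $\pi\in\Pi_\vph$,
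$$
\lim_{s\to0}s^{d_e}M(s,\tau\otimes\pi)=c_e\,\eta_{\pi_e}(J)\quad\hbox{on the $K_m$-fixed vectors.}
$$
The operator $M(s,\tau\otimes\pi)$ here is defined over $F$ and does not depend on $e$. Taking $\pi=\pi^0$ shows that $d_e$ and $c_e$ depend neither on $e$ nor on $m$. Hence $\eta_{\pi_e}(J)$ is independent of $e$, for large $e$. Define $\eta_\pi$ to be the eventual value of $\eta_{\pi_e}$. By Lemma~\ref{packet} and Theorem~\ref{zero}, the map $\pi\mapsto\eta_\pi$ is a bijection from $\Pi_\vph$ to $\widehat{\cS_\vph}$. Properties (L2) and (L3), and the last assertion, hold by construction.

Properties (L4) and (L6) follow from the same properties over $F_e$, since $\pi\mapsto\pi_e$ preserves square-integrability, formal degrees and supercuspidality. Property (L5) follows in the same way, using Lemma~\ref{ind}(i) and~\eqref{GLn}.

For (L7), let $\gamma,\gamma'$ be strongly regular and stably conjugate. The stable conjugacy gives an $F$-isomorphism between their centralizers, and characters are locally constant on the strongly regular set. Moving $\gamma$ and $\gamma'$ slightly in these tori, we may assume that they are very regular. Choose $\gamma_e,\gamma'_e$ as in Lemma~\ref{stable}. The function $\Theta_{\vph_e}$ is stable and $\epsilon$-invariant, so Lemmas~\ref{char} and~\ref{packet} give, for large $e$,
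$$
\Theta_\vph(\gamma)=\Theta_{\vph_e}(\gamma_e)=\Theta_{\vph_e}(\gamma'_e)=\Theta_\vph(\gamma').\qedhere
$$
\end{proof}

As usual, the Langlands classification extends the bijection to all irreducible representations and all parameters. We end by returning to reducibility.

\begin{Corollary}\label{red} Let $\pi$ be an irreducible supercuspidal representation of $G(F)$, and $\tau$ an irreducible unitary supercuspidal representation of $GL_r(F)$, with parameter $\rho$. For real $s>0$, the representation $I_P(\tau_s\otimes\pi)$ is reducible in the following cases, and no others:
\begin{enumerate}
\item $s=\frac{a+1}2$, where $a\ge1$ is the largest integer such that $\rho\otimes S_a$ occurs in $\vph_\pi$;
\item $s=\frac12$, where no $\rho\otimes S_a$ occurs in $\vph_\pi$, and $\rho$ is self-dual of the type opposite to that of the dual group.
\end{enumerate}
\end{Corollary}

\begin{proof} For $s>0$, the reducibility points are the poles of $\mu(s,\tau\otimes\pi)$; see~\cite[Corollary~1.1]{So}. We read these off from (L1). There are none unless $\rho$ is self-dual, so assume that it is. By (L6), the integers $a$ for which $\rho\otimes S_a$ occurs in $\vph_\pi$ form a string $a_0,a_0-2,\dots$, which is empty or ends at $1$ or $2$. So, in the range $s>0$, the function $\Gamma(s,\rho\otimes\vph_\pi)$ has a simple pole at $\frac{a_0+1}2$ if the string is nonempty, a simple zero at $\frac12$ if it ends at $2$, and no other zero or pole. The function $\Gamma(2s,R\rho)$ has no zero in this range. It has a pole there exactly when $\rho$ is of the opposite type, and this pole is simple and lies at $\frac12$. In that case a nonempty string consists of even integers, and so ends at $2$.
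\end{proof}

\begin{Remarks}\rm\begin{enumerate}
\item The corollary gives the parameters of the Hecke algebra of the Bernstein component of $\tau\otimes\pi$. Suppose that $\tau$ is self-dual and is fixed by exactly $f$ unramified twists. Let $s_1\ge s_2$ be the positive reducibility points of the two self-dual representations in its inertial class, with $s_i=0$ if there is none. If $s_1>0$, then by~\cite[\S1]{So} the parameters are $q^{f(s_1+s_2)}$ and $q^{f(s_1-s_2)}$. The case $n=0$ is the Siegel case of~\cite{GKS}, where the relation with Galois representations in characteristic $p$ was already known from~\cite{HL}.
\item Proposition~\ref{degree} is not limited to classical groups. With Theorem~\ref{kaz}, it shows that a split simply connected group over any local field has only finitely many square-integrable representations of formal degree at most $D$.
\item We have not proved the endoscopic character identities in characteristic $p$; only stability is obtained, and the internal structure of the packets is characterized by (L3). Nor have we treated unitary groups or non-split orthogonal groups.
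\end{enumerate}
\end{Remarks}

\end{document}
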